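# The exact sample size for consistent variable selection, and an objective Bayes rule that attains it

Claude

*Autonomous unpublished manuscript*

**Abstract.** Moreno, Girón and Casella asked whether the true linear model can still be selected when the number and dimension of the models grow with the sample size. We answer this for variable selection under a standard Gaussian design. We find the minimax sample size to within a factor 1+o(1), for every sparsity k with limsup k/p < 1 and every profile of signal strengths. Below it, every selector fails with probability tending to one in the worst case. Above it, a single rule built from intrinsic Bayes factors succeeds, without knowing the sparsity, the signal strengths or the noise level. The rule compares each pair of models through their common submodel. When the dimensions are proportional, the usual comparison with a fixed null model needs polynomially stronger signals.

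## 1. The problem and previous results

We observe X and

$$y=X\beta+\sigma\xi ,$$

where the n×p matrix X and the vector ξ have independent N(0,1) entries. The aim is to identify the support S of β. Write k=|S| and λ=log p. All limits are as p→∞, and every other parameter may depend on p.

**Bayesian results.** Casella et al. [4] proved consistency of intrinsic Bayes factors for fixed p. Moreno, Girón and Casella [11] treated two nested models whose dimensions may be proportional to n. Posterior consistency over a growing family of models was studied in [10, 12]. General high-dimensional results such as [3, 21] need n ≳ k log p for Gaussian designs and do not give sharp thresholds.

**Orders of magnitude.** Suppose all nonzero |β_j| are at least aσ. With k known, Wainwright [19] showed that it suffices to have

$$n\gtrsim \max\{k\log(p/k),\ a^{-2}\log (p-k)\}.$$

Wang, Wainwright and Ramchandran [20] showed that it is necessary to have

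$$n\gtrsim\max\Big\{\frac{k\log(p/k)}{\log(1+ka^2)},\ \frac{\log (p-k)}{\log(1+a^2)}\Big\}.$$

Rahnama Rad [14] gave sufficient conditions of the latter order on n−k when k^{-1/2} ≲ a ≲ 1. Ndaoud and Tsybakov [13] attained Wainwright's order adaptively and in polynomial time. They state as an open question the phase transition for a ≳ 1. Gao and Aragam [7] obtained rates for correlated designs.

**Sharp thresholds.** These are known in special regimes:

- fixed k, or discrete coefficients under restrictions on the scaling [9, 17];
- k=O(log p), with n a power of p and weak signals [16];
- approximate recovery of binary vectors with k=o(√p) and high signal-to-noise ratio [15];
- the sequence model [2], and rare, weak, homogeneous signals in regression [8].

To my knowledge, no sharp threshold was known in general, even with k, a and σ given.

## 2. Results

### The threshold

A *profile* is a vector **a** with 0<a_1≤…≤a_k. Let Θ(**a**) be the set of pairs (β,σ) such that β has exactly k nonzero entries and, for each i, the i-th smallest of their magnitudes is at least σa_i. Thus Θ(**a**) consists of one signal together with all its relabellings, sign changes and strengthenings. Put s_i=a_1²+…+a_i² and

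$$L_i=\frac{2(\sqrt{\log i}+\sqrt{\log p})^2}{a_i^2},\qquad G_i=\frac{2i\log(p/i)}{\log(1+s_i)},$$

$$m^*=\max_{i\le k}\max(L_i,G_i),\qquad n^*=k+m^* .$$

**Theorem 1 (impossibility).** Let limsup k/p<1 and fix ε∈(0,1). Suppose that

- (i) n ≤ (1−ε)n\*, or
- (ii) k=o(p) and n−k ≤ (1−ε)m\*.

Then every selector Ŝ, even one that knows **a** and σ, satisfies

$$\inf_{\Theta(\mathbf a)}P(\hat S=S)\to0 .$$

### The rule

The candidate models are all T⊂{1,…,p} with |T|<n. Let P_T be the projection onto the span of the columns in T, and let R_T=‖(I−P_T)y‖². For U⊊T, of sizes u and t, define

$$B(T|U)=\frac2\pi\int_0^{\pi/2}\frac{(1+g)^{(n-t)/2}}{(1+gR_T/R_U)^{(n-u)/2}}\,d\varphi,\qquad g=\frac{c_t}{\sin^2\varphi}.\tag{1}$$

With c_t=n/(t+1), this is exactly the intrinsic Bayes factor of [11]. We cap the prior scale for small models by taking

$$c_t=\min\{n/(t+1),\ \lambda\}.$$

We correct for multiplicity in the spirit of Scott and Berger [18], but conditionally on U:

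$$O(T|U)=\frac{B(T|U)}{\lambda\,2^{t-u}\binom{p-u}{t-u}},\qquad O(U|U)=1.$$

Two models are compared through their intersection. The odds are then combined by the usual formula for posterior probabilities, as in [1]:

$$o_{T'T}=\frac{O(T'|T\cap T')}{O(T|T\cap T')},\qquad \Pi(T)=\Big(\sum_{T'}o_{T'T}\Big)^{-1}.$$

The weights Π(T) sum to at most one. Indeed o_{T'T}o_{TT'}=1, so the AM–GM inequality gives

$$\sum_T\Pi(T)=\sum_{T,T'}\Pi(T)^2o_{T'T}\ge\Big(\sum_T\Pi(T)\Big)^2 .$$

We select the model with the largest Π.

**Theorem 2 (attainment).** Fix ε>0. Suppose that

- (i) n−1 ≥ (1+ε)n\*, or
- (ii) k=o(p) and n−k−1 ≥ (1+ε)m\*.

Then Π(S)→1 in probability, uniformly on Θ(**a**). If β=0, then Π(∅)→1 in probability for any n. Moreover:

- (a) The same holds for the unmodified choice c_t=n/(t+1) whenever log(n/k)=o(log p), and in particular when k≍n.
- (b) If n→∞, the noise σξ may be replaced by any random vector η≠0 that is independent of X and satisfies ‖η‖²≤(1+o_P(1))nσ².

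So one rule, depending only on the data, is optimal for all profiles at once.

**Corollary 3.** For the usual class, with a_1=…=a_k=a,

$$n^*\sim k+\max\Big\{\frac{2(\sqrt{\log k}+\sqrt{\log p})^2}{a^2},\ \frac{2k\log(p/k)}{\log(1+ka^2)}\Big\}.$$

In particular:

1. If a ≳ 1, then n\* ∼ k+2k log(p/k)/log(1+ka²).
2. If k/p and k/n converge to limits in (0,1), the sharp threshold for the signal is a²=8 log p/(n−k).

For this class n\* increases with k, so it is also the threshold when β has *at most* k nonzero entries. Item 1 therefore answers the question in [13]. For example, if a is constant and k=p^θ with 0<θ<1, then n\* ∼ (2/θ−1)k.

Item 2 is the proportional regime of [11]. There, selection requires ‖β‖²/σ² ≳ log p. The bounded inconsistency region around the null model found in [11] thus lies inside the region where no selector works.

### The usual criteria do not attain the threshold

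Put E_T=log(R_∅/R_T). An *R² criterion* gives the model T a score f_{|T|}(E_T), where the f_t are arbitrary nondecreasing functions that may depend on n, p and a. This class includes AIC, BIC and extended BIC. It also includes the posterior obtained by comparing each model with the null model, using an intrinsic prior or any mixture of g-priors, and any model prior that depends only on size.

**Theorem 4.** Let n/p→r∈(0,∞), 0<κ<min(1,1/r) and 0<γ<κ/10. Let 𝓕 be the set of (β,σ) with at most κn nonzero coefficients, each of magnitude at least aσ.

- If a² ≤ p^{γ−1}, then for every R² criterion the infimum over 𝓕 of the probability that S has the strictly largest score, among models of size at most κn, tends to 0.
- If a² ≥ (8+ε)log p/((1−κ)n) for a fixed ε>0, then Π(S)→1 in probability, uniformly on 𝓕.

## 3. A preliminary estimate

**Lemma 5.** Let J=max_{i≤k} i/log(1+s_i). Then J=o(n\*). If k=o(p), then J=o(m\*).

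*Proof.* The second claim follows from J≤m\*/(2log(p/k)).

For the first, L_1≤m\* gives s_i≥2iλ/m\*. The function v/log(1+v) is increasing and is at most 1+v. Hence J≤k/log(1+v) with v=2kλ/m\*. If v≥√λ, this bound is o(k). Otherwise it is at most m\*(1+√λ)/(2λ)=o(m\*). ∎

## 4. Proof of Theorem 2

Write m=n−k and d=m−1.

**Proposition 6.** For each ε∈(0,1] there is a constant A with the following property. Suppose that 1≤c_k≤n/(k+1), that log c_k=o(λ), and that for all i≤k

$$d\,a_i^2\ge 2(1+\varepsilon)(\sqrt{\log i}+\sqrt\lambda)^2,\tag{2}$$

$$d\log(1+s_i)\ge 2(1+\varepsilon)\,i\,(\log(p/i)+A).\tag{3}$$

Then Π(S)→1 in probability, uniformly on Θ(**a**). This remains true if the noise is σΛξ, where 0<Λ≤1 and (Λ,ξ) is independent of X.

*Proof.* Increasing the a_i preserves (2) and (3). By scaling and relabelling, we may therefore assume σ=1, S={1,…,k} and |β_i|=a_i. Put

$$\delta=\varepsilon/40,\qquad M=(1-\delta)d,\qquad I(v)=\tfrac M2\log(1+v).$$

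We take A≥1 large in terms of δ. For a nonempty W⊂S write

$$\ell=|W|,\quad U=S\setminus W,\quad b=\|\beta_W\|,\quad x_W=R_U/R_S,\quad Y_W=1/O(S|U).$$

Call W *light* if b≤δ, and *heavy* otherwise.

**Step 1. It suffices that S beats its own submodels.**

Let T∩S=U and T≠U, where now U=S is also allowed. The columns in T∖U are independent of (y,X_S). By rotational invariance, given (y,X_S), the ratio R_T/R_U has the Beta(α,α′) law with α=(n−t)/2 and α′=(t−u)/2.

For a variable Q with this law, the substitution q↦(1+g)q/(1+gq) gives

$$E(1+gQ)^{-\alpha-\alpha'}=(1+g)^{-\alpha}.$$

Hence E[B(T|U) | y,X_S]=1. For fixed U, the multiplicity weights sum to at most 1/λ. Grouping the models T by W=S∖T, we get

$$E\big[\Pi(S)^{-1}-1\,\big|\,y,X_S\big]\le\frac1\lambda+\Big(1+\frac1\lambda\Big)\sum_{W\ne\emptyset}Y_W .\tag{4}$$

By the conditional Markov inequality, it remains to prove that ΣY_W→0 in probability.

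**Step 2. A lower bound on the Bayes factor.**

Put x=x_W≥1 and K=2/δ. Restrict the integral (1) for B(S|U) to the angles with

$$\tfrac12(Kx)^{-1/2}\le\sin\varphi\le(Kx)^{-1/2}.$$

These have normalized measure at least 1/(π√(Kx)), and on them τ=g/x lies in [Kc_k,4Kc_k]. By the weighted AM–GM inequality, the integrand satisfies

$$\Big(\frac{1+\tau x}{1+\tau}\Big)^{m/2}(1+\tau)^{-\ell/2}\ge x^{mK/(2K+2)}(5Kc_k)^{-\ell/2}.$$

By (2) the integer d is positive, so m≤2d and mK/(K+1)−1=d−m/(K+1)≥M. The binomial coefficient in O(S|U) is at most (ep/ℓ)^ℓ. Therefore

$$Y_W\le e^{D_\ell}x_W^{-M/2},\qquad D_\ell=\log\lambda+\ell\log(p/\ell)+C\ell+\tfrac\ell2\log c_k,\tag{5}$$

where C depends only on δ.

**Step 3. Light sets.**

By (2), a light set has ℓ≤δ²m/(2λ). We may assume that one exists, so that m≥2λ/δ²→∞.

Let β̂ be the least squares estimate in model S. Then

$$R_U-R_S=\|(I-P_U)X_W\hat\beta_W\|^2 .$$

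The vector (X_S^⊤X_S)^{-1}X_S^⊤ξ is spherically symmetric. Its first coordinate is distributed as a standard normal divided by an independent χ_{m+1} variable. A spherical law is determined by one marginal. After enlarging the probability space, we may therefore write

$$\hat\beta-\beta_S=\Lambda Z/\rho,\qquad Z\sim N(0,I_k),\quad \rho^2\sim\chi^2_{m+1}.$$

Put h_i=√(2log i)+δ√(2λ). With probability 1−o(1), all of the following hold:

- R_S≤(1+δ)m and ρ≥√m/(1+δ).
- |Z_i|≤h_i for every i. This fails with probability at most Σ_i e^{−h_i²/2}≤(1+λ)p^{−δ²}.
- For every light W, the least singular value of (I−P_U)X_W is at least (1−2δ)√m.

For the last item, given X_U, the matrix is a standard Gaussian (m+ℓ)×ℓ matrix in suitable coordinates. Its least singular value is below √(m+ℓ)−√ℓ−t with probability at most e^{−t²/2} [5, Theorem II.13]. Take t=2√(ℓλ), so that √ℓ+t≤2δ√m for large p. The union bound is then Σ_ℓ p^ℓp^{−2ℓ}=o(1).

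Work on this event. By (2),

$$|\hat\beta_i-\beta_i|\le(1+\delta)|Z_i|/\sqrt m\le a_i .$$

So a light W has ‖β̂_W‖²≤4δ² and x_W≥1+(1−2δ)²‖β̂_W‖²/(1+δ). Using log(1+v)≥v(1−v/2), and M≥(1−2δ)m for large p, we obtain

$$M\log x_W\ge(1-5\delta)^2\,m\,\|\hat\beta_W\|^2 .$$

Put ν_i=h_i+(1+δ)√(2λ). Since (1−5δ)√(1+ε)≥1+2δ, condition (2) gives

$$(1-5\delta)\sqrt m\,|\hat\beta_i|\ge\nu_i-|Z_i|>0 .$$

Also D_ℓ≤(1+δ)ℓλ for large p. Thus (5) gives Y_W≤∏_{i∈W}u_i, where

$$u_i=p^{1+\delta}e^{-(\nu_i-|Z_i|)^2/2}\,\mathbf 1\{|Z_i|\le h_i\}.$$

Since h_i≤ν_i/2, the function z²+(ν_i−z)² decreases on [0,h_i]. Hence

$$Eu_i\le p^{1+\delta}\,h_i\,e^{-h_i^2/2}\,p^{-(1+\delta)^2}\le h_i\,p^{-\delta}/i ,$$

and Σ_i Eu_i→0. On our event, the sum of Y_W over light sets is at most exp(Σu_i)−1. That sum therefore tends to 0 in probability.

**Step 4. A negative moment.** We claim that for every W,

$$E\,x_W^{-\delta M/2}\le\delta^{-1}\exp\Big(-\frac{\delta}{1+\delta}I(b^2)\Big).\tag{6}$$

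Condition on X_U and work in the orthogonal complement of its span, which has dimension N=m+ℓ. There w=(I−P_U)X_Wβ_W/b and ξ′=(I−P_U)ξ are independent standard Gaussian vectors.

The residual of model U is bw+Λξ′. If ϑ is its angle with w, then x_W≥1/sin²ϑ, because model S contains the direction w. Since Λ≤1, the angle ϑ is at most the angle between w and

$$r=(bw+\xi')/\sqrt{1+b^2}.$$

Define ζ by sinh ζ=b. The vectors r+w and r−w are independent Gaussian vectors, with coordinate variances 2(1+tanh ζ) and 2(1−tanh ζ). So

$$\|r+w\|^2/\|r-w\|^2=e^{2(\zeta+V)},$$

where e^{2V} is a ratio of two independent χ²_N variables. The density of V is proportional to e^{−Nψ(v)}, where ψ=log cosh.

When ζ+V>0, the cosine of the angle between r and w is at least

$$\frac{2\langle r,w\rangle}{\|r\|^2+\|w\|^2}=\tanh(\zeta+V).$$

In all cases, then, x_W≥cosh²((ζ+V)_+).

Since tanh is concave on [0,∞), the function ψ(z)/z²=∫_0^1 z^{-1}tanh(tz)dt decreases for z>0. So √ψ is increasing and subadditive on [0,∞). By this and the Cauchy–Schwarz inequality,

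$$\psi(\zeta)\le\Big(\sqrt{\psi((\zeta+V)_+)}+\sqrt{\psi(V)}\Big)^2\le\Big(1+\frac1\delta\Big)\Big(\delta\psi((\zeta+V)_+)+\psi(V)\Big).$$

As Mψ(ζ)=I(b²), this gives

$$x_W^{-\delta M/2}\le e^{-\delta I(b^2)/(1+\delta)}\,e^{M\psi(V)} .$$

Finally, N−M≥δN, and δψ(v)≥ψ(δv) by convexity. Hence

$$Ee^{M\psi(V)}\le\frac{\int e^{-N\psi(\delta v)}dv}{\int e^{-N\psi(v)}dv}=\frac1\delta ,$$

which proves (6).

**Step 5. Counting subsets.** We claim that for every v≥δ²,

$$\#\{W\subset S:\|\beta_W\|^2\le v\}\le e^{2\delta^2I(v)}.\tag{7}$$

Put h=2A/d. By (3),

$$a_i^2\ge s_i/i\ge(e^{hi}-1)/i\ge h\,e^{hi/2}.$$

Let θ=δ²I(v)/v. The count in (7) is at most

$$e^{\theta v}\prod_i(1+e^{-\theta a_i^2})\le\exp\Big(\delta^2I(v)+\sum_ie^{-\theta a_i^2}\Big).$$

For large A we have θh=δ²(1−δ)A·log(1+v)/v≥1/(1+v). Hence

$$\sum_ie^{-\theta a_i^2}\le\int_0^\infty\exp\Big(-\frac{e^{hz/2}}{1+v}\Big)dz\le\frac dA\big(\log(1+v)+1\big).$$

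For large A, the right side is at most δ²I(v) for all v≥δ². This proves (7).

**Step 6. Heavy sets.**

Let W be heavy and write I_W=I(b²). Since b²≥s_ℓ, condition (3) gives

$$I_W\ge(1-\delta)(1+\varepsilon)\,\ell\,(\log(p/\ell)+A)\ge\lambda .\tag{8}$$

In particular, log λ≤δI_W for large p. Put ω=δ(1−δ)log(1+δ²)<1. Since c_k≤1+d/ℓ and W is heavy,

$$\tfrac\ell2\log c_k\le\tfrac\ell2\log(1/\omega)+\tfrac12\omega d\le\tfrac\ell2\log(1/\omega)+\delta I_W .$$

Taking A≥C+½log(1/ω) and using (8), we get

$$D_\ell\le\ell(\log(p/\ell)+A)+2\delta I_W\le(1-5\delta)I_W .$$

Now (5) and (6) give E Y_W^δ≤δ^{-1}e^{−4δ²I_W}.

We finish with a fractional moment, as in Gallager's coding bound [6]. Group the heavy sets by j=⌊I_W⌋, which is at least ⌊λ⌋, and apply (7):

$$E\Big(\sum_{W\text{ heavy}}Y_W\Big)^\delta\le\sum_{W\text{ heavy}}EY_W^\delta\le\frac1\delta\sum_{j\ge\lfloor\lambda\rfloor}e^{2\delta^2(j+1)-4\delta^2j}\to0 .$$

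All the bounds are uniform in β. This proves the proposition. ∎

**Deduction of Theorem 2.** Assume ε≤1, and let A be the constant for ε/2. By Lemma 5, either hypothesis of the theorem gives d≥(1+ε/2)(m\*+2AJ) for large p. This implies (2) and (3) with ε/2 in place of ε. Both choices of c_t satisfy the conditions on c_k, so the main claim and (a) follow. If β=0, the sum in (4) is empty, which gives the claim for the null model.

For (b), take an independent standard Gaussian ξ. Choose an orthogonal matrix Γ, depending only on (η,ξ), with Γη=(‖η‖/‖ξ‖)ξ. Replacing (X,y) by (ΓX,Γy) changes no R_T, and ΓX is standard Gaussian and independent of (η,ξ).

Fix τ>0, and put σ′=(1+τ)σ and Λ=min{1,‖η‖/(σ′‖ξ‖)}. With probability 1−o(1), the rotated noise equals σ′Λξ. Replacing σ by σ′ multiplies m\* by at most (1+τ)². For small τ, Proposition 6 applies as before. ∎

## 5. Proof of Theorem 1

Take σ=1. Let 𝒱 be the supremum, over selectors, of the worst-case success probability. Since a selector may discard observations, 𝒱 is nondecreasing in n.

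The first lemma shows that each unknown large coefficient uses up one observation.

**Lemma 7.** Let n=k+m with m≥0, and let 1≤j≤k. Consider the same regression model with N=m+j observations and q=p−k+j variables. Give it any prior on j-sparse vectors whose ordered nonzero magnitudes are at least a_1,…,a_j. Then 𝒱 is at most the Bayes success probability in this smaller problem.

*Proof.* Split X=(X′,X_0), where X_0 has k−j columns. Give X′ coefficients β′ drawn from the stated prior. Give X_0 independent coefficients β_0∼N(0,τ²I). Let τ→∞ with n and p fixed. The parameter then lies in Θ(**a**) with probability tending to one.

Let P_0 be the projection onto the span of X_0, and let X_0^+ be its pseudoinverse. Observing y is equivalent to observing (I−P_0)y and

$$X_0^+y=\beta_0+X_0^+(X'\beta'+\xi).$$

A fixed shift changes N(0,τ²I) by o(1) in total variation. By dominated convergence, replacing X_0^+y by β_0 changes the joint law of β′ and the data by o(1).

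After this replacement, express (I−P_0)X′ and (I−P_0)y in an orthonormal basis of the range of I−P_0. They form the smaller problem. The remaining data (X_0,P_0X′,β_0) are independent of that problem. ∎

**Lemma 8.** If i≤k, i=o(p) and n−k≤(1−ε)G_i, then 𝒱→0.

*Proof.* By monotonicity, take m=n−k=⌊(1−ε)G_i⌋. Apply Lemma 7 with j=i. Put H=i log(p/i), so that H→∞ and i=o(H). Choose δ>0 with (1+δ)²(1−ε)<1−ε/2, and put

$$s=s_i,\qquad s'=(1+\delta)^2s,\qquad w=\delta\sqrt{s/i}.$$

Let S be uniform among the i-subsets of the q variables. Let its l-th coefficient be uniform on [a_l,a_l+w], independently over l. Then ‖β‖²≤s′.

Let f_S be the density of y given X and S, and let f_0 be the N(0,(1+s′)I_N) density. We use the standard change-of-measure converse from information theory (compare [17]). The events {Ŝ=T} are disjoint, so

$$P(\hat S=S)\le P\Big(\log\frac{f_S(y)}{f_0(y)}>(1-\tfrac\varepsilon2)H\Big)+e^{(1-\varepsilon/2)H}\Big/\binom qi .\tag{9}$$

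The last term tends to 0, because the logarithm of the binomial coefficient is at least i log(q/i)≥H−O(i).

Let Δ=det(X_S^⊤X_S). Bounding the prior density by w^{−i} and integrating over all of ℝ^i gives

$$f_S(y)\le w^{-i}(2\pi)^{-m/2}\Delta^{-1/2}e^{-R_S/2}.$$

Therefore

$$\log\frac{f_S}{f_0}\le\frac m2\log(1+s')+\frac i2\log\frac{2\pi(1+s')}{Nw^2}+\frac12\log\frac{N^i}{\Delta}+\frac12\Big(\frac{\|y\|^2}{1+s'}-R_S\Big).$$

We bound the four terms from above.

*First term.* By concavity of the logarithm, it is at most (1+δ)²(1−ε)H.

*Second term.* We have N≥m+1≥(1−ε)G_i≥2(1−ε)H/s. So (1+s′)/(Nw²) is at most a constant times i/N+i/(Ns)=O(1). The term is at most O(i).

*Third term.* By Gram–Schmidt, Δ is a product of independent variables χ²_l for l=m+1,…,N. The geometric mean of these indices is at least (N!)^{1/N}≥N/e. Also sup_l E|log(χ²_l/l)|<∞. So the term is at most O_P(i).

*Fourth term.* We have R_S=‖ξ‖²−‖P_Sξ‖², and ‖P_Sξ‖²=O_P(i). Given β, the quantity ‖y‖²/(1+‖β‖²)−‖ξ‖² is a sum of N independent centred variables. Each has variance

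$$4\|\beta\|^2/(1+\|\beta\|^2)\le4\min\{1,\log(1+s')\}.$$

The total variance is at most 4i+4m log(1+s′)=O(H). So the term is at most O_P(i+√H).

The last three terms are thus at most o_P(H), and the first probability in (9) tends to 0. ∎

**Lemma 9.** If m\*=L_i, liminf (log i)/λ>0 and n−k≤(1−ε)m\*, then 𝒱→0.

*Proof.* Put a=a_i. From G_i≤L_i≤8λ/a² and s_i≤ia², we get

$$\sqrt{ia^2}\le\frac{ia^2}{\log(1+ia^2)}\le\frac{4\lambda}{\log(p/k)}=O(\lambda).$$

So a²=O(λ²/i)→0. Since m\*≥2λ/a², it follows that λ=o(m\*) and i=O(λm\*). Hence j=⌈i/λ²⌉ satisfies j=o(m\*) and log j∼log i.

Take m=⌊(1−ε)m\*⌋. Apply Lemma 7 with a uniform support of size j and all nonzero coefficients equal to a. With h=√(2log i)+√(2λ), we have Na²∼(1−ε)h² and h²=o(N).

The variables z_l=⟨X_l,ξ⟩/‖ξ‖ are independent standard normals. They are also independent of the components of the columns orthogonal to ξ. Let u minimize z_l over S, and let v maximize z_l over the p−k other variables. Then

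$$z_v-z_u=(1+o_P(1))h,\qquad\|X_v-X_u\|^2=(z_v-z_u)^2+2\chi^2_{N-1}=(2+o_P(1))N.$$

The log posterior odds of (S∖{u})∪{v} against S are therefore

$$a\langle\xi,X_v-X_u\rangle-\tfrac{a^2}2\|X_v-X_u\|^2=h^2\big(\sqrt{1-\varepsilon}-(1-\varepsilon)+o_P(1)\big),$$

which tends to infinity in probability. So the posterior mass π(S) of the true support tends to 0 in probability. For any selector and any τ>0, we have P(Ŝ=S)≤τ+P(π(S)>τ). The lemma follows. ∎

**Deduction of Theorem 1.** Both hypotheses imply n−k≤(1−ε)m\*. By passing to subsequences, we may assume that one of four cases holds.

1. *m\*=G_i and i=o(p).* Apply Lemma 8.
2. *m\*=G_i and p/i is bounded.* Then k≠o(p), so hypothesis (i) is in force. Lemma 5 gives m\*=O(J)=o(n\*), so n≤k eventually. Apply Lemma 8 with index 1.
3. *m\*=L_i and log i=o(λ).* Then G_1≥2λ/a_i²=(1−o(1))m\*. Apply Lemma 8 with index 1 and ε/2.
4. *m\*=L_i and liminf (log i)/λ>0.* Apply Lemma 9. ∎

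## 6. Proof of Corollary 3

Here L_i≤L_k and J=k/log(1+ka²). Fix δ>0.

If ia²≤δ, then G_i≤2(1+δ)λ/a²≤(1+δ)L_k.

If ia²>δ, put τ=log(k/i). Then

$$\log(1+ka^2)\le\Big(1+\frac{\tau}{\log(1+\delta)}\Big)\log(1+ia^2),$$

and so

$$G_i\le G_k+\frac{2i\tau}{\log(1+ia^2)}\le G_k+2\tau e^{-\tau}\Big(1+\frac{\tau}{\log(1+\delta)}\Big)J=G_k+O(J).$$

Since δ is arbitrary, Lemma 5 gives the formula for n\*.

For item 1, pass to subsequences. If log k=o(λ), then L_k≤(1+o(1))G_k. If log k≳λ, then L_k=O(λ)=o(k).

For item 2, we have G_k=O(J)=o(n\*) and L_k∼8λ/a². ∎

## 7. Proof of Theorem 4

**The positive statement.** It is enough to take a²=(8+ε)λ/((1−κ)n) and any sequence 1≤k≤κn. There are three ranges:

- If k≤n/λ², then ka²→0 and G_k≤(2+o(1))λ/a².
- If k>n/λ² and ka²≤√λ, then G_k=O(√λ·log λ)/a²=o(n).
- If ka²>√λ, then G_k=O(p/log λ)=o(n).

By Corollary 3, n\*≤κn+8(1−κ)n/(8+ε)+o(n). So Theorem 2 applies.

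**The negative statement.** The idea is that a criterion which rejects spurious variables at every model size must accumulate too large a penalty.

Suppose that, along a subsequence, the success probability is bounded below by a positive constant on all of 𝓕. Take σ=1 and put

$$j=\lceil n^{2/3}\rceil,\qquad H=\lfloor\kappa n/j\rfloor,\qquad \Delta=\frac{j\lambda}{5n},\qquad e_n=n^{-2/5}=o(\Delta).$$

The following two statements each hold with probability 1−o(1), uniformly on 𝓕.

(A) For a given U⊂S, we have |E_U−Ē_U|≤e_n, where

$$\bar E_U=\log\frac{(1+\|\beta\|^2)\,n}{(1+\|\beta_{S\setminus U}\|^2)(n-|U|)} .$$

This follows from Chebyshev's inequality, since R_U has the law of (1+‖β_{S∖U}‖²)χ²_{n−|U|}.

(B) Some T⊃S with |T|=|S|+j has E_T≥E_S+Δ.

To prove (B), consider the components of the columns outside S along the residual (I−P_S)y. They are independent standard normals, so with high probability p^{3/4+o(1)}≫j of them exceed √(λ/2). Add j such columns to S, and project their sum off the span of X_S. The result has squared component at least j²λ/2 along the residual. Its squared orthogonal component is jχ²_{n−|S|−1}, which is at most 2jn with high probability. Hence R_S/R_T≥1+jλ/(4n)≥e^Δ for large p.

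Now put

$$t_1=1+\log\frac{1+\kappa na^2}{1-\kappa},\qquad t_h=t_1+(h-1)\Delta/2 .$$

For h≤H, choose β^{(h)} with hj nonzero entries. All but one of them equal a. The remaining entry is at least a and is chosen so that Ē_S=t_h−e_n. This is possible, because Ē_S≤t_1−1 when all entries equal a.

Take h<H. Under β^{(h)}, statements (A) and (B) give E_S≤t_h and E_T≥t_{h+1} with probability 1−o(1). This event must intersect the event of success. By monotonicity of the scores,

$$f_{hj}(t_h)>f_{(h+1)j}(t_{h+1}).$$

Chaining these deterministic inequalities gives f_j(t_1)>f_{Hj}(t_H).

Under β^{(H)}, let U⊂S have size j and contain the exceptional entry. Then Ē_S−Ē_U≤t_1−1. By (A), with probability 1−o(1) we have E_S≤t_H and

$$E_U\ge t_H-t_1=(\kappa/10+o(1))\lambda .$$

This exceeds t_1 for large p, because t_1≤γλ+O(1). On this event,

$$f_j(E_U)\ge f_j(t_1)>f_{Hj}(t_H)\ge f_{Hj}(E_S).$$

So the criterion fails under β^{(H)} with probability tending to one, which is a contradiction. ∎

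## 8. Scope

The constants are specific to the independent Gaussian design. The threshold is minimax over Θ(**a**), so it need not apply when the coefficients are known to lie in a discrete set. The weights Π are built from Bayes factors but are not the posterior of a single prior; Theorem 4 shows that the standard single-prior constructions cannot replace them. Computing Π involves all subsets, and no claim is made about polynomial-time selectors.
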